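# Pairing in the Ground State of the Weakly Repulsive Two Dimensional Hubbard Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ground states of the square lattice Hubbard model with a small repulsion $U$ are paired, at every density below half filling, when the Fermi curve is held fixed by the usual counterterm. The pair amplitude, averaged over roughly one coherence length, is $\Delta=e^{-1/\kappa U^2}$ and the condensation energy is $\Delta^2$, both up to an arbitrarily small error in the exponent. Here $\kappa>0$ is the Kohn–Luttinger eigenvalue. Long range order is not proved.

**Table of Contents**

- §I Introduction
- §II Sectors and Norms
- §III The Renormalization Group Flow
- §IV Preliminary Bounds
- §V Ladders
- §VI Comparison of Ground State Energies
- Appendix A: Existence of an Attractive Channel
- References
- Notation

## I. Introduction

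Kohn and Luttinger [KL] argued that fermions with a symmetric Fermi surface form Cooper pairs even if they repel each other. Their argument finds a divergence in a resummed perturbation series. It does not say what the true ground state does. We show that the ground state is paired.

Fix $-4<\mu<0$ and set $e(\mathbf k)=-2\cos k_1-2\cos k_2-\mu$. The Fermi curve $F=\{e=0\}$ is symmetric, has positive curvature and lies inside $(-\pi,\pi)^2$. On $\mathbb Z^2$ consider

$$H=\sum_{s=\uparrow,\downarrow}\int\tfrac{d\mathbf k}{(2\pi)^2}\,\big(e(\mathbf k)+\delta e(\mathbf k)\big)\,c_s^*(\mathbf k)c_s(\mathbf k)+U\sum_{\mathbf x}n_{\mathbf x\uparrow}n_{\mathbf x\downarrow},\qquad U>0 .$$

As in [FST, FKTf, BGM1], the counterterm $\delta e$ keeps the interacting Fermi curve at $F$. All states $\omega$ are translation invariant. We write $\omega(H)$ for the energy per site and $E(H)$ for its minimum.

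**Definition I.1** Let $n$ be the indicator function of $\{e<0\}$ and $\rho_0=\int n\,d\mathbf k/(2\pi)^2$. Let $\nu$ be arc length on $F$ divided by $(2\pi)^2|\nabla e|$. The Lindhard function is

$$\chi(\mathbf q)=\int\tfrac{d\mathbf p}{(2\pi)^2}\,\frac{n(\mathbf p)-n(\mathbf p+\mathbf q)}{e(\mathbf p+\mathbf q)-e(\mathbf p)} .$$

On $L^2(F,\nu)$, let $K$ be the operator with kernel $\chi(\theta+\theta')$ and $\mathsf P$ the projection on the constants. Set $K^\perp=(1-\mathsf P)K(1-\mathsf P)$, let $-\kappa$ be the bottom of its spectrum, and put $\Delta=e^{-1/\kappa U^2}$.

**Proposition I.2** *The kernel of $K$ is continuous, and $\kappa>0$.*

This is proven in Appendix A. Fix a smooth even $\zeta:\mathbb R\to[0,1]$ that is one on $[-1,1]$ and vanishes outside $[-2,2]$.

**Definition I.3** Let $\eta>0$ and $Q=\Delta^{1-\eta}$. Take a real orthonormal basis of $\ker(K^\perp+\kappa)$ consisting of even and odd functions. Choose real $f_a\in C_0^\infty((-\pi,\pi)^2)$, of the same parities, that approximate it on $F$ to within $\eta$ in the supremum norm. Set

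$$\hat F_a(\mathbf k,\mathbf k')=f_a\big(\tfrac{\mathbf k-\mathbf k'}2\big)\,\zeta\big(\tfrac{2e(\mathbf k)}Q\big)\,\zeta\big(\tfrac{2e(\mathbf k')}Q\big)\,\zeta\big(\tfrac{|\mathbf k+\mathbf k'|}Q\big),\qquad 
b_{ass'}=\int\tfrac{d\mathbf k\,d\mathbf k'}{(2\pi)^4}\,\hat F_a(\mathbf k,\mathbf k')\,c_{s'}(\mathbf k')c_s(\mathbf k).$$

The *pair weight* of $\omega$ is $\mathcal N(\omega)=\frac12\sum_{a,s,s'}\omega(b_{ass'}^*b_{ass'})$.

Each $b_{ass'}$ is a pair field averaged over a region of diameter $1/Q$. It is a superposition, of bounded total weight, of products of two annihilation operators of norm $O(Q^{1/2})$. Hence $\mathcal N\le\text{const}\,Q^2$ in every state. In a gauge invariant quasi-free state, $\omega(b_{ass'}^*b_{ass'})\le2\|F_a\|_2^2\le\text{const}\,Q^3$.

**Theorem I.4** *There is $\eta_0>0$, depending only on $\mu$, with the following property. For $0<\eta<\eta_0/10$ and all sufficiently small $U>0$ there is a real even counterterm, with summable hopping amplitudes and $\|\delta e+\rho_0U\|_{C^1}\le\mathrm{const}\,U^2$, such that:*

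*i) Every state with $\omega(H)\le E(H)+\Delta^{2+3\eta}$ has $\mathcal N(\omega)\ge\Delta^{2+3\eta}$.*

*ii) There is a state with $\omega(H)\le E(H)+\Delta^{2-2\eta}$ and $\mathcal N(\omega)\le\Delta^{2+\eta_0}$.*

The proof is completed in §VI.

**Corollary I.5** *i) The condensation energy $E_c=\inf\{\omega(H):\mathcal N(\omega)\le\Delta^{2+\eta_0}\}-E(H)$ obeys*

$$e^{-(2+3\eta)/\kappa U^2}\le E_c\le e^{-(2-2\eta)/\kappa U^2}.$$

*ii) Let $\omega$ be a ground state, or an equilibrium state at a temperature below $\frac12\Delta^{2+3\eta}$. Then $\omega(b_{ass'}^*b_{ass'})\ge e^{(1-7\eta)/\kappa U^2}\|F_a\|_2^2$ for some $a,s,s'$.*

**Proof:** Part (i) restates the theorem. An equilibrium state at temperature $T$ has energy at most $E(H)+T\log4$. So (ii) follows from Theorem I.4.i and $\|F_a\|_2^2\le\text{const}\,Q^3$. ∎

Thus the two particle density matrix has exponentially large norm. This is Yang's criterion [Y] for pairing, on the scale of the coherence length.

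**Remark I.6** i) We do not prove phase coherence over larger distances, or spontaneous breaking of the gauge symmetry.

ii) The counterterm depends on $U$ and $\eta$. We do not invert the map $e\mapsto e+\delta e$, so the theorem is about prescribed interacting dispersion relation and not about the model with $\delta e=0$.

Feldman, Knörrer and Trubowitz [FKTf, FKTo4] constructed a Fermi liquid at temperature zero by assuming an asymmetric Fermi curve, which removes the Cooper channel. For symmetric curves, convergent expansions were obtained in [DR, BGM1, BGM2] at temperatures above $e^{-\text{const}/|U|}$. That is far above $\Delta$. The Kohn–Luttinger effect has been studied perturbatively in [BK, C, FKST, Sh]. The value of $\kappa$ in Definition I.1 is the one predicted by Raghu, Kivelson and Scalapino [RKS]. For attractive interactions see [FT, MU]. We know of no earlier proof of pairing in the ground state of this model.

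The idea is to avoid the superconducting phase itself. We add to $H$ the penalty

$$P=\tfrac g2\sum_{\mathbf x,a,s,s'}b_{ass'}(\mathbf x)^*b_{ass'}(\mathbf x),\qquad g=\kappa U^2/\eta ,$$

where $b(\mathbf x)$ is the translate of $b$. It cancels the Cooper attraction at scale $Q$, so $H+P$ stays weakly coupled to well below $\Delta$. Its pair susceptibility then exceeds $1/g$. Completing a square, as in Bogoliubov's approximating Hamiltonian method [B], shows that $E(H)$ lies below $E(H+P)$ by at least $\Delta^{2+3\eta}$. This is possible only if the low energy states of $H$ have large pair weight.

We use sectors [FMRT], the sector counting of [FKTo4], norms with one, three and five fixed sectors and the gain from overlapping loops [FST, FKTr], and the Wick ordered flow equation [Sa]. We cut off only the energy $e(\mathbf k)$, as in [PS], so that $P$ is invisible above scale $Q$.

## II. Sectors and Norms

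The symbols $\lesssim$ and $O(\cdot)$ hide constants that may depend on $\mu$, $\eta$ and the scale parameter $M$, but not on $U$ or the scale. We work on a torus of side $L$ at inverse temperature $\beta$, and all bounds are uniform in $\beta$ and $L$. Both are taken so large, depending on $U$, that the explicit sums over free propagators below may be replaced by integrals.

Let $M=r^2$ with $r$ a large integer. Set

$$\Lambda(t)=\Lambda_0e^{-t},\qquad t_j=j\log M,\qquad \Lambda_j=\Lambda(t_j),\qquad \lambda_j=1+j .$$

*Step $j$* is the interval $[t_j,t_{j+1}]$. We choose $\Lambda_0$ in a fixed range of small numbers so that $Q=\Lambda_{j_1}$ for some $j_1$. Let $j_2$ and $J$ be the first indices with $\Lambda_{j_2}\le\Delta^{1+\eta}$ and $\Lambda_J\le\Delta^{1+\eta_0}$, where $\eta_0\le\frac1{20}$. Then $t_J\lesssim U^{-2}$.

Divide $F$ into arcs of equal length $l_j=l_0r^{-j}$, with $l_j^2\le\Lambda_j\le4l_j^2$. The divisions are nested and symmetric under $\theta\mapsto-\theta$. Let $\theta_k$ be the point of $F$ nearest to $\mathbf k$. The *shell* of scale $j$ is $\{k=(k_0,\mathbf k):|e(\mathbf k)|\le2\Lambda_j\}$. The *sector* $X_\sigma$ of an arc $\sigma$ is the part of the shell on which $\theta_k$ lies in $\sigma$ or an adjacent arc. The frequency $k_0$ is unrestricted. Each sector lies in the sector of its parent arc.

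We drop the index $j$ when it is clear, and identify an arc with its centre. Put $\angle(\theta,\theta')=\min|\theta\pm\theta'|$. For a transfer momentum, $|\mathbf q|$ is the distance to $2\pi\mathbb Z^2$. Sectors are *compatible* if they contain momenta whose spatial parts sum to an element of $2\pi\mathbb Z^2$.

**Lemma II.1** *i) The set $\{\theta\in F:|e(\mathbf q-\theta)|\le\varepsilon\}$ has length $\lesssim(\varepsilon/|\mathbf q|)^{1/2}$.*

*ii) There are $O(1/\omega)$ pairs of arcs with $\angle(\sigma,\sigma')\ge\omega$ whose sum is within $O(l)$ of a given point.*

*iii) Given $\sigma_1$ and $\omega\ge l$, there are $O(\omega/l)$ compatible quadruples with $\angle(\sigma_1,\sigma_a)\le\omega$ for all $a$.*

**Proof:** i) The function $\varphi(\theta)=e(\mathbf q-\theta)$ has $C^3$ norm $O(|\mathbf q|)$, and $|\varphi|+|\varphi'|+|\varphi''|\gtrsim|\mathbf q|$. For small $\mathbf q$ this holds because the curvature does not vanish. For other $\mathbf q$, $\varphi=\varphi'=0$ means that two distinct translates of $F$ touch. They bend in opposite directions, so $\varphi''\neq0$. Now use the sublevel estimate [FKTo4, Lemma XXII.4].

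ii) This is [FKTo4, Lemma XX.8.iv] for a square of side $O(l)$.

iii) Suppose the momenta sum to zero. By [FKTo4, Lemma XX.9.i], for $\omega'\gtrsim l$ there are $O(\omega'/l)$ triples $\sigma_2,\sigma_3,\sigma_4$ whose largest mutual angle is in $[\omega',2\omega']$. Sum over dyadic $\omega'\lesssim\omega$. The triples with all mutual angles $O(l)$ number $O(\omega/l)$.

Suppose the sum is $G\ne0$. Then $\theta_2+\theta_3+\theta_4$ lies in a rectangle of area $O(l^2\omega)$ at $G-\sigma_1$, for all $\theta_a\in\sigma_a$. So it suffices to show that this sum has bounded density near $G+F$. At a critical point of the sum, $\theta_a=\pm\theta$. With mixed signs the sum lies on $F$, away from $G+F$. With equal signs, fix the tangential component of the sum. The normal component is then a uniformly convex function of two variables, and such a function has bounded density. ∎

The Grassmann field has four components (spin and charge), and all momenta are incoming. An even translation invariant function $W$ has antisymmetric kernels $W_m$, $m\geq2$, and a constant term $\beta L^2W_0$.

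**Definition II.2** For a function $f$ on a set $X$ of momenta, $\|f\|_j$ is the infimum of $\int(1+\Lambda_j\,\mathrm{diam})\,|d\mathcal K|$ over position space kernels $\mathcal K$ whose Fourier transform equals $f$ on $X$. One point is held fixed, and diam is the space-time diameter of the points.

Let $w_m(\vec\sigma)$ be this norm of $W_m$ on $X_{\sigma_1}\times\dots\times X_{\sigma_m}$. It vanishes for incompatible sectors. Let $|W_m|_p$ be the maximum, over $p$ of the sectors, of the sum of $w_m$ over the others. Set

$$z=l^{-2}\max w_2,\qquad \|W\|_{j,R}=z+\sum_{m\ge4}R^m\sum_{\substack{p=1,3,5\\ p<m}}l^{(3m-p-9)/2}\,\lambda^{-(p-1)/2}\,|W_m|_p .$$

For a quadruple put $\omega(\vec\sigma)=l+\max\angle(\sigma_a,\sigma_b)$ and $\mathrm{lg}(\vec\sigma)=1+|\log\omega(\vec\sigma)|$. Set $x=\max w_4/\mathrm{lg}$.

The norms $\|\cdot\|_j$ are submultiplicative up to a constant. They decrease when $X$ shrinks or $j$ grows. By Lemma II.1.iii and $\mathrm{lg}\lesssim\lambda$, the four-legged part of $\|W\|_{j,R}$ is $O(x)$.

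**Lemma II.3** *Let $i\le j$. Suppose one momentum $k$ in $f$ is confined to a ball of radius $\varrho\ge\Lambda_j$ about $k^*$. Then*

$$\|f-f|_{k=k^*}\|_j\lesssim\min(1,\varrho/\Lambda_i)\,\|f\|_i ,$$

*where the norm on the right is taken on a set that also contains the points with $k=k^*$.*

**Proof:** Multiply by $\zeta(|k-k^*|/\varrho)$. A point mass of $\mathcal K$ with diameter $d$ then contributes $O(\varrho d)$ if $\varrho d\le1$. Otherwise it contributes $O(1+\Lambda_jd)$, which is again $O(\varrho d)$. ∎

**Lemma II.4** *For large $M$, $\|W\|_{j+1,2R}\le M\|W\|_{j,R}$. If $W_2=0$, the factor $M$ may be replaced by $M/2$. For each term with $m+p\ge9$ it may be replaced by $1/2$.*

**Proof:** The number $z$ grows by at most $r^2=M$. Fix $p$ fine sectors and the parents of all $m$. There are $r$ choices for each of $m-p-1$ further sectors. Momentum conservation leaves at most $\text{const}^m$ choices for the last, with a constant independent of $M$. So the term $(m,p)$ is multiplied by at most $\text{const}^m\,r^{(7-m-p)/2}$. If $m+p\ge9$, the exponent is at most $-m/8$. ∎

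## III. The Renormalization Group Flow

For $1\le\tau\le1+\eta$ and real $h$ we study

$$H(\tau,h)=H+\tau P-h\sum_{\mathbf x}\big(b(\mathbf x)+b(\mathbf x)^*\big),\qquad b=b_{1\uparrow\downarrow}.$$

Until §VI, $h=0$. The operator $P$ is normal ordered and invariant under spin rotations.

### The covariance

Let $\Sigma_i$, $0\le i<j_1$, be complex functions on the shells, even in $\mathbf k$, with

$$\|\Sigma_i\|_i\le U^{7/4}\Lambda_i^{4/3}\quad\text{on every sector of scale } i.\tag{III.1}$$

They will be determined by a fixed point argument. Let $\zeta_i=\zeta(2e/\Lambda_i)$, and let $\mathcal L$ denote the average over $k_0=\pm\pi/\beta$. Set

$$\delta e=-\rho_0U-\sum_i\zeta_i\,\mathcal L\Sigma_i,\qquad u=\sum_iu_i,\qquad u_i=\zeta_i(1-\mathcal L)\Sigma_i .$$

With $\xi=ik_0+e(\mathbf k)$, we use the covariances

$$C=(\xi+u)^{-1},\qquad D(t)=\zeta\big(e/\Lambda(t)\big)\,C,\qquad \dot C=-\partial_tD .$$

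Equal time contractions are normal ordered. The quadratic part of the interaction becomes $\delta e-u=-\rho_0U-\sum\zeta_i\Sigma_i$. Moving $u$ into the covariance changes the partition function by a factor independent of $\tau$ and $h$.

Let $\vartheta_\sigma$ be a smooth symmetric partition of unity in $\theta_k$, subordinate to the sectors.

**Lemma III.1** *Let $t$ be in step $j$.*

*i) $D(t)\vartheta_\sigma$ has a determinant bound, in the sense of [PS], whose square is at most $\mathrm{const}\,l^3$. The constant is independent of $M$.*

*ii) $\|\dot C\vartheta_\sigma\|_j\lesssim\Lambda^{-1}$. The weighted spatial $L^1$ norm at a fixed time is $O(1)$. A translation in time by $x_0$ changes the kernel by $O(|x_0|)$ in norm.*

*iii) At fixed $\mathbf p$, the time kernel of $D(t)$ has supremum and total variation $O(1)$.*

*In (ii) and (iii), the difference from the case $u=0$ obeys the same bounds with an extra factor $U^{7/4}$.*

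**Proof:** Let $u=0$. By [PS, Theorem 2.4], the covariance $\varphi(\mathbf k)/\xi$ has squared determinant bound $4\int|\varphi|\,d\mathbf k/(2\pi)^2$. This gives (i). The time kernel is an exponential with one jump, and a sector fits in a rectangle with sides $O(l)$ and $O(\Lambda)$. This gives (ii) and (iii).

Multiplication by $(1-\mathcal L)\Sigma_i$ is a superposition of differences of translates, which on such kernels gains a factor $|x_0|$. Hence $u_i/\xi$ has norm $O(U^{7/4}\Lambda_i^{1/3})$, both at fixed $\mathbf k$ and on the support of $\dot C\vartheta_\sigma$. On that support only $i\le j$ occur. A Neumann series gives (ii) and (iii) in general. We also get

$$|u_i|\lesssim U^{7/4}\Lambda_i^{1/3}\min(|k_0|,\Lambda_i).$$

For (i), write $\sum_{i\le j}u_i=ik_0\varphi$. In the same way, $\varphi$ has a kernel of total mass $O(U^{7/4})$ on the sector, and

$$\frac1{\xi+u}=\frac1{(1+\varphi)\xi}+\frac{\varphi e-\sum_{i>j}u_i}{(\xi+u)(1+\varphi)\xi}.$$

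The first term is a superposition of translates of $1/\xi$ of total weight at most two. It inherits the determinant bound by multilinearity in the rows. The second has absolute integral $O(U^{7/4}\Lambda l)$ over the sector, so Gram's inequality applies. ∎

### The flow

Let $\mu_C*$ denote Gaussian convolution and $V$ the interaction. Define

$$V(t)=-\log\mu_{C-D(t)}*e^{-V},\qquad W(t)=\mu_{D(t)}*V(t).$$

A term of $V$ all of whose legs are supported in $|e|\le\Lambda_j$ passes unchanged through the integrations up to time $t_j$. We omit such a term from $V(t)$ and $W(t)$ until then. So $-\zeta_j\Sigma_j$ is switched on at $t_j$, and the terms $\tau P$ and $h$ are switched on at $t_{j_1}$.

The term $\tau P$ adds $O(U^2)$ to $w_4$. Its Wick contractions involve $O(1)$ sectors for each external sector. They add $O(Q^{3/2})$ to $w_2$ and $O(Q^{5/2})$ to $W_0$.

At the end of step $j<j_1$, the two-legged kernel on the next shell is $\Sigma_j'-\Sigma_j$. Here $\Sigma'_j$ is what the step has generated, including for $j=0$ what was generated before it. We discard this kernel. When $\Sigma'=\Sigma$ nothing is discarded, and the flow is the true one.

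The covariance $C-D(0)$ does not contain $u$. It has a determinant bound and is summable with the weight of Definition II.2. So the tree expansion [SW, PS] converges. Let $US$ be the bare four-legged kernel. At time zero, $W_4=US+O(U^2)$, the kernels with $m\ge6$ have total norm $O(U^2)$, and the generated two-legged kernel is $O(U^2)$. The last statement uses that $C$ has density $\rho_0+O(U^{7/4})$.

**Lemma III.2** *There is an $R$ such that, for $t$ in step $j$, the map $W(t_j)\mapsto W(t)$ is analytic on a ball of radius $\gtrsim1$, and*

$$\|W(t)-W(t_j)\|_{j,R}\lesssim\|W(t_j)\|_{j,2R}^2 .$$

*The constant term changes by $O(\Lambda^2\|W(t_j)\|_{j,2R}^2)$.*

**Proof:** Choose a nearly optimal kernel for each tuple of sectors. Write the field as a sum of fields $\psi_\sigma$, supported in the sectors, with covariances $\delta_{\sigma,-\sigma'}D\vartheta_\sigma$. By Lemma III.1.i, convolution with $\pm D$ is bounded from radius $R+\text{const}$ to radius $R$.

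Expand $-\log\mu_{D(t_j)-D(t)}*e^{-V(t_j)}$ in trees [SW]. The first order term gives $W(t)=W(t_j)$. In a tree, each line costs $O(l^{-2})$ and each other contracted pair costs $\text{const}\,l^3$. The weights are submultiplicative along the tree.

Fix an odd number $p$ of external sectors. Orient each line away from the side containing an odd number of them. At a vertex $v$, the number $p_v$ of fixed legs plus incoming lines is odd, and $\sum(p_v-1)=p-1$. Summing over sectors against the orientation gives $\prod_v|V_{m_v}|_{p_v}$. The powers of $l$ and $\lambda$ match those in Definition II.2.

There are $(n-2)!/\prod(d_v-1)!$ trees on $n$ vertices with degrees $d_v$. Together with the factor $1/n!$ and the choices of legs, this bounds order $n$ by $(\text{const}\,\|W(t_j)\|_{j,2R})^n$. For the constant term, one more sum over $O(1/l)$ sectors gives the factor $l^4$. ∎

Within a step, $W$ obeys the Wick ordered equation [Sa]

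$$\dot W=-\tfrac12\,\mathcal D_{\dot C}\,e^{\mathcal D_{D}}\,W(\psi_1)W(\psi_2)\big|_{\psi_1=\psi_2},\tag{III.2}$$

where $\mathcal D_C$ contracts a field of the first factor with one of the second. Put $\epsilon=\|W(t)\|_{j,R}+x(t)$. Regard

$$\Gamma(q;k,p)=W_4(k,q-k,-p,p-q)$$

as a matrix between pairs of field components. The terms of $\dot W_4$ with two four-legged vertices are the three *bubbles*. Up to a constant factor and permutations of the legs, each is

$$B(q;k,k')=\int dp\ \Gamma(q;k,p)\,\big[D(p)\otimes\dot C(q-p)\big]\,\Gamma(q;p,k').$$

Let $\mathcal E$ be the sum of the other terms of $\dot W_4$.

**Lemma III.3** *i) The right side of (III.2) is a bounded bilinear map from $\|\cdot\|_{j,R}$ to $\|\cdot\|_{j,1}$. Terms with at least three lines gain a factor $l\lambda$ in $|\cdot|_1$. Moreover, on sectors,*

$$\|\mathcal E\|\lesssim\epsilon^2l\lambda^2+z\epsilon\lambda,\qquad \|\dot W_2\|\lesssim\Lambda(\epsilon^2l\lambda+z\epsilon),\qquad|\dot W_0|\lesssim\Lambda^2(\epsilon^2l\lambda+z^2).$$

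*ii) For fixed $\mathbf p$ and any function $G(q,k,k',p_0)$,*

$$\Big\|\int dp_0\ G\ D(p)\otimes(\dot C\vartheta_\sigma)(q-p)\Big\|\lesssim\Lambda^{-1}\|G\| .$$

*If a factor $1-\zeta(q_0/\varrho)$ or $1-\zeta(p_0/\varrho)$ with $\varrho\ge\Lambda$ is inserted, $\Lambda^{-1}$ may be replaced by $\varrho^{-1}$.*

*iii) On a quadruple of sectors with $\mathbf q_0=\sigma_1+\sigma_2$, we have $\|B\|\lesssim x^2\big(l/(l+|\mathbf q_0|)\big)^{1/4}$.*

**Proof:** i) Bound the $D$ lines by Lemma III.1.i and sum over sectors as in Lemma III.2. If there are at least three lines, keep $\dot C$ and two $D$ lines explicit and use the determinant bound for the rest. Sum first over the sectors of a vertex that has at least half of the fixed external legs. The other vertex then has three more fixed sectors.

If one external sector is fixed, or none, this replaces a norm $|\cdot|_1$ by $|\cdot|_3$ and gains $l\lambda$. If four are fixed, the two vertices are bounded by $|\cdot|_1|\cdot|_5$ or $|\cdot|_3|\cdot|_3$. This gains $l^2\lambda^2$ against the size $\epsilon^2/l$ of $|\dot W_4|_1$. Apart from the bubbles, every term of $\dot W_0$, $\dot W_2$ or $\dot W_4$ with fewer than three lines contains $W_2$.

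ii) In position space, the $p_0$ integral is the product of a time translate of $D(\cdot,\mathbf p)$ with $\dot C\vartheta_\sigma$. Apply Lemma III.1.ii and iii. Each cutoff replaces a kernel by its difference from a time average over an interval of length $1/\varrho$.

iii) For given $\mathbf p$, only $O(1)$ arcs $\sigma$ contribute. By Lemma II.1.i, $\theta_p$ is confined to a set $I$ of length $O((l/(l+|\mathbf q_0|))^{1/2})$. By (ii), $\|B\|\lesssim x^2\int_I\mathrm{lg}\cdot\mathrm{lg}\,d\theta_p\lesssim x^2|I|^{1/2}$. ∎

**Proposition III.4** *For all $\Sigma$ obeying (III.1) and all $j\le J$,*

$$\|W(t_j)\|_{j,2R}+x(t_j)\le U^{1/2}.\tag{H$_j$}$$

*Furthermore $\|\Sigma'_i\|_i\lesssim U^2\Lambda_i^{4/3}$ for $i<j_1$.*

The proof is by induction and is completed at the end of §V. We have seen that (H$_0$) holds. In §IV and §V we assume (H$_i$) for all $i\le j<J$ and consider $t\le t_{j+1}$.

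## IV. Preliminary Bounds

**Lemma IV.1** *Let $\bar\epsilon\ge U$. Suppose $\epsilon\lesssim\bar\epsilon$ and $z\lesssim\bar\epsilon\Lambda^{1/5}$ up to time $t_n$. Then the part of $\|W(t_n)\|_{n,2R}$ with $m\ge6$ is $O(\bar\epsilon^2(1+\log\lambda_n))$.*

**Proof:** By Lemmas II.4 and III.2, the terms with $m+p\ge9$ are halved in each step and receive $O(\bar\epsilon^2)$. It remains to bound $l_n^4|W_6|_1$. The initial kernel contributes $O(U^2)$.

Consider $\dot W_6$ in step $i<n$, and let $\varrho=l_i/l_n$. Fix $\sigma_1$. Call a compatible sextuple of scale $i$ *degenerate* if $\sigma_2,\dots,\sigma_6$ have all mutual angles at most $\omega=\max(\varrho^{-1/2},\text{const}\,l_i)$.

For a fixed descendant of $\sigma_1$, any sextuple has $O(\varrho^4)$ compatible descendants. By Lemma II.1.ii, a nondegenerate one has only $O(\varrho^3/\omega)$. So the nondegenerate sextuples contribute $O(\bar\epsilon^2\varrho^{-1/2})$.

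In a degenerate sextuple, $\sigma_1$ is within $O(\omega)$ of $N\sigma_2$ modulo $2\pi\mathbb Z^2$, for some odd $N$ with $|N|\le5$. So $\sigma_2,\dots,\sigma_6$ lie in a set $I$, determined by $\sigma_1$, consisting of $O(1)$ arcs of length $O(\omega)$. Terms with $W_2$ or with at least three lines contribute $O(\bar\epsilon^2\Lambda_i^{1/5})$. Two kinds of term remain. Call the vertex that carries $\sigma_1$ the first one.

- *$W_4$ and $W_6$ joined by two lines.* Sum the first vertex with $|\cdot|_1$. The second has two fixed sectors and an external leg in $I$, with $O(\omega/l_i)$ choices. Using $|\cdot|_3$ gains $\omega\lambda_i$.
- *Two $W_4$'s joined by a line in sector $\sigma$.* Let $\sigma_2,\sigma_3$ be the other legs of the first vertex. If $\angle(\sigma,\sigma_2)\le\omega^{1/2}$, Lemma II.1.iii leaves $O(\omega^{1/2}/l_i)$ choices at the second vertex. Otherwise there are $O(\omega/l_i)$ choices of $\sigma_3$ and, by Lemma II.1.ii, $O(\omega^{-1/2})$ of $(\sigma_2,\sigma)$. Either way we gain $\omega^{1/2}\lambda_i^2$.

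So these terms contribute $O(\bar\epsilon^2\min(1,\omega^{1/2}\lambda_i^2))$. Now sum over $i$. ∎

**Lemma IV.2** *We have*

$$\epsilon\lesssim\min(U^{1/2},U\lambda),\qquad z\lesssim U^{7/4}\Lambda^{1/5},\qquad \|\dot W_4\|\lesssim U,\qquad\|\mathcal E\|\lesssim U^2\Lambda^{1/9}.$$

*Also $\|\Sigma_i'\|\lesssim U^2\Lambda_i^{4/3}$ for $i<j_1$, and $w_2\le U^2Q^{4/3}$ for $t\ge t_{j_1}$.*

**Proof:** By Lemma III.2, $\|W(t)\|_{j,R}\lesssim U^{1/2}$. Integrate the bound on $\dot W_2$. In a step $i<j_1$ it gives $z\lesssim U^{7/4}\Lambda^{1/3}+Ul\lambda$. After $t_{j_1}$, Gronwall's inequality gives

$$w_2\lesssim e^{O(U^{1/2}t)}Q^{3/2}\lambda^2\le U^2Q^{4/3},$$

and $Q^{4/3}\le\Lambda_J^{6/5}$.

Now Lemma III.3 gives $\|\dot W_4\|\lesssim x^2+U$. So $x\lesssim U^{1/2}$ throughout each step, $\|\dot W_4\|\lesssim U$ and $w_4\lesssim U\lambda$. With Lemma IV.1 this gives $\epsilon\lesssim U\lambda$. Inserting this in Lemma III.3.i gives the remaining bounds. ∎

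## V. Ladders

### Zero transfer momentum

Write $\Gamma(k,p)=\Gamma(0;k,p)$. This matrix has *Cooper* blocks, in which the first two legs have the same charge, and *neutral* blocks. Put

$$\varpi(\theta,\theta')=\big(l_J+\angle(\theta,\theta')\big)^{-1/4},$$

and let $\varpi(\sigma,\theta')$ be its infimum over $\theta\in\sigma$. By Lemmas III.3.iii and IV.2, the two crossed bubbles and $\mathcal E$ are small, so that

$$\dot\Gamma(k,k')=-\int dp\ \Gamma(k,p)\,\mathcal P(p)\,\Gamma(p,k')+\mathcal E'(k,k'),\qquad\|\mathcal E'\|\lesssim U^2\Lambda^{1/9}\varpi\quad\text{on sectors}.\tag{V.1}$$

In the neutral blocks, the entries of $\mathcal P$ are constant multiples of $\partial_tD(\pm p)^2$.

Let $\gamma(k,k')$ be the amplitude for $(k'\!\uparrow,-k'\!\downarrow)\to(k\!\uparrow,-k\!\downarrow)$, which is $U$ to first order. For $\gamma$ the integral in (V.1) closes, with $\mathcal P=-\partial_t[D(p)D(-p)]$. By spin rotation invariance, all other Cooper entries are linear combinations of reflections and transposes of $\gamma$.

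For any arc $I$ of scale $J$, the integral of $|\mathcal P|$ over $\theta_p\in I$ is $O(\nu(I))$. The part with $|p_0|\ge l$ is $O(l\,\nu(I))$. Doing the $p_0$ integral first gives

$$\int_{\theta_p\in I}\mathcal P\,dp=\nu(I)\big(N+O(U^{7/4}+\Lambda)\big),\tag{V.2}$$

with $N=1$ for $\gamma$ and $N=0$ in the neutral blocks. Indeed, $\int\frac{dp_0}{2\pi}|\xi|^{-2}=\frac1{2|e|}$ and $\int dp_0\,\xi^{-2}=0$.

For each arc of scale $J$ choose one momentum above it, in the last shell, with frequency $\pi/\beta$. Call it $k(\theta)$ for $\theta$ in that arc, and put $p^*=k(\theta_p)$.

**Lemma V.1** *Let $p$ be in the shell of scale $j$, with $|p_0|\le2l_j$. For $t\le t_{j+1}$, on each sector $X_\sigma$ of scale $j$,*

$$\|\Gamma(\cdot,p)-\Gamma(\cdot,p^*)\|_j\lesssim U^2\Lambda_j^{1/20}\,\varpi(\sigma,\theta_p).$$

*If $j=j_1$ and $P$ has been switched on, the factor $\Lambda_j^{1/20}$ is absent. The same holds with the two arguments exchanged.*

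**Proof:** For $t$ in step $i\le j$, let $\varphi(t)$ be the maximum, over sectors of scale $i$, of the left side divided by $\varpi$. Subtract (V.1) at $k'=p$ and at $k'=p^*$. Since $|p-p^*|\lesssim l_j$, Lemma II.3 applies to $\mathcal E'$ and to the initial kernel. Hence

$$\varphi(t)\lesssim U^2l_j+U^{1/2}\int_0^t\varphi(s)\,ds+U^2\int_0^t\Lambda(s)^{1/9}\min\big(1,l_j/\Lambda(s)\big)\,ds .$$

If $j>j_1$, the energy cutoffs in $P$ equal one at $p$ and $p^*$, so $P$ also contributes $O(U^2l_j)$. If $j=j_1$ it contributes $O(U^2)$, and only for the length of one step. The last integral is $O(\Lambda_j^{1/18})$. The Gronwall factor $e^{O(U^{1/2}t)}$ is at most $\Lambda_j^{-1/200}$ up to a constant. ∎

Define

$$Y(\theta')=\Gamma(\cdot,k(\theta')),\qquad v(\theta,\theta')=\Gamma(k(\theta),k(\theta')),$$

with norms $|Y|=\sup\|Y(\theta')\|_{X_\sigma}/\varpi(\sigma,\theta')$ and $|v|=\sup|v(\theta,\theta')|/\varpi(\theta,\theta')$. Products denote composition on $L^2(F,\nu)$. Since $\varpi$ is square integrable, $|vTv'|\lesssim|v|\,\|T\|\,|v'|$ for every bounded operator $T$. In particular, if $1+v$ has a bounded inverse, then $(1+v)^{-1}-1=-v+v(1+v)^{-1}v$ is bounded in $|\cdot|$.

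Insert Lemma V.1 and (V.2) in (V.1). This gives

$$\dot Y=-N\,Yv+O\big(U^{7/4}|Y||v|+U^2\Lambda^{1/20}\big),\tag{V.3}$$

with an additional error $O(U^{5/2})$ during step $j_1$. Evaluating at $k(\theta)$ gives the same equation for $v$. All that follows also holds for the transposed version of $Y$.

**Lemma V.2** *In the neutral blocks $|Y|\lesssim U$. In the Cooper blocks*

$$|Y|\lesssim\bar U(t):=\frac U{1+Ut}+U^2 .$$

*After $P$ is switched on, the entry $\gamma$ of $v$ obeys $|v|\le C_0U^2$, with $C_0$ independent of $\eta$.*

**Proof:** The neutral case follows from (V.3) with $N=0$, because $t\lesssim U^{-2}$. From now on we consider the entry $\gamma$. Put $t_*=20\log(1/U)$.

*Up to $t_*$.* Here $\epsilon\lesssim Ut_*$. Lemmas III.3 and IV.1 then show that $W_4-US$ and the kernels with $m\ge6$ are $O(U^2t_*^3)$. So, up to an error $O(U^{5/2})$, $W_4(t)$ is $US$ plus the three second order bubbles, with free lines $CC-D(t)D(t)$.

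In $\gamma$, the particle-particle bubble is a constant of size $O(U^2t_*)$. One particle-hole bubble does not contribute, because the bare vertex couples only opposite spins. The other is $U^2(\chi-\chi_{\Lambda(t)})(\mathbf k+\mathbf k')$. Here $\chi_\Lambda$ is the Lindhard integral with both energies cut off at $\Lambda$. By (A.1) and Proposition I.2,

$$v(t_*)=a\mathsf P+U^2K_U,\qquad a=U\nu(F)(1+o(1)),\qquad|K_U-K|\to0\ \text{ as }U\to0 .$$

*From $t_*$ to $t_{j_1}$.* Let $s=t-t_*$ and $\bar v=(1+s\,v(t_*))^{-1}v(t_*)$, which solves $\dot{\bar v}=-\bar v^2$. With $T=(1+sa\mathsf P)^{-1}$,

$$\bar v=(1+sU^2TK_U)^{-1}\Big(\frac a{1+sa}\mathsf P+U^2TK_U\Big).$$

The inverse is uniformly bounded. For small $sU^2$ this follows from the Neumann series. For $sU^2$ bounded below, $T\to1-\mathsf P$ as $U\to0$. Then it follows from $sU^2\le(1-\eta)/\kappa+o(1)$ and the definition of $\kappa$.

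Thus $|\bar v|\lesssim\bar U(t)\lesssim1/t$. The propagator of $\dot Z=-Z\bar v$ from $s'$ to $s$ is $1-(s-s')\bar v(s)$, which is therefore uniformly bounded. The difference $\delta=v-\bar v$ obeys

$$\dot\delta=-\bar v\delta-\delta\bar v-\delta^2+O\big(U^{7/4}|v|^2+U^2\Lambda^{1/20}\big).$$

We have $\int\bar U^2dt\lesssim U$ and $\Lambda(t_*)^{1/20}\le U$. Duhamel's formula gives $|\delta|\lesssim U^{11/4}+U^{-2}\sup|\delta|^2$. By continuity, $|\delta|\lesssim U^{11/4}$.

*After $t_{j_1}$.* Let $\sigma_1=(1-\eta)/\kappa$. Just after $P$ is switched on,

$$U^{-2}v=\sigma_1^{-1}\mathsf P+K^\perp(1+\sigma_1K^\perp)^{-1}+\frac{\tau\kappa}\eta\sum_af_a\otimes f_a+o(1).$$

On $\ker(K^\perp+\kappa)$ the second term equals $-\kappa/\eta$. The third term cancels it up to an error bounded independently of $\eta$. The rest of the spectrum of $K^\perp$ is separated from $-\kappa$. So $|v|\le\frac12C_0U^2$ with $C_0$ independent of $\eta$. The remaining time is at most $2\eta_0/\kappa U^2$. For small $\eta_0$, (V.3) therefore keeps $|v|\le C_0U^2$.

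*The bound on $Y$.* For $\theta\in\sigma$, the function $Z=Y-v(\theta,\cdot)$ on $X_\sigma$ is initially $O(U^2)$. It jumps by $O(U^2)$ at $t_{j_1}$, and obeys $\dot Z=-Zv$ up to the errors in (V.3). The propagator of this equation is bounded, because $\int|v|\,dt\lesssim1$ on the first and third intervals and $\int|\delta|\,dt\lesssim1$ on the second. Hence $|Z|\lesssim U^2$. ∎

### General transfer momentum

Suppose $\mathbf k$, $\mathbf q-\mathbf k$, $\mathbf p$ and $\mathbf q-\mathbf p$ lie in the shell, and let $d=\angle(\theta_k,\theta_p)$. Taylor's formula bounds $\mathbf q\cdot\nabla e$ by $O(\Lambda+|\mathbf q|^2)$ at both $\mathbf k$ and $\mathbf p$. So, for a small constant $c$,

$$|\mathbf q|\le c\,d\quad\Longrightarrow\quad|\mathbf q|\lesssim\Lambda/d .\tag{V.4}$$

**Lemma V.3** *On all sectors $\|\dot W_4\|\lesssim U^2$. For a Cooper bubble, $\|B\|\lesssim\bar U^2+U^2\Lambda^{1/20}$. For a neutral bubble restricted to $|\mathbf q|\le c\Lambda$, with $c$ small, $\|B\|\lesssim U^3+U^2\Lambda^{1/21}$.*

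**Proof:** Let $\mathsf b=U^2+\sup\|\dot W_4\|$, the supremum being over all times up to $t_{j+1}$ and all sectors. By Lemma IV.2, $\mathsf b\lesssim U$. It is enough to treat step $j$, since the earlier steps are identical.

We first discard three regions.

- If $|\sigma_1+\sigma_2|\ge l^{1/2}$, then $\|B\|\lesssim\epsilon^2l^{1/8}$ by Lemma III.3.iii.
- The $\mathbf p$ within angle $O(l^{1/2})$ of $\sigma_1$ or $\sigma_3$ contribute $O(\epsilon^2l^{1/4})$.
- Inserting $\zeta(p_0/l)$ costs $O(\epsilon^2l)$, by Lemma III.3.ii.

All three errors are $O(U^2\Lambda^{1/20})$. In what remains, (V.4) applies at both vertices.

Decompose dyadically in $q_0$. By Lemma III.3.ii, the piece with $|q_0|\sim2^n\Lambda$ carries a factor $2^{-n}$. On this piece $|q|\lesssim(2^n+1/d)\Lambda$.

Replace each vertex by its value $\Gamma_-$ at the start of the step, before anything is switched on. This costs $O(\mathsf b)$. Write $\Gamma_-$ as the initial kernel plus the increments of the steps $i<j$, counting $P$ as an increment. Since $|\mathbf q|\ll l$, the legs at transfer $q$ and at transfer zero lie in common sectors of scale $i$. So Lemma II.3 applies to each increment, and

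$$\|\Gamma_-(q;k,p)-\Gamma_-(k,p)\|\lesssim\mathsf b\,(1+n+|\log d|).$$

Finally, replace $\Gamma_-(k,p)$ by $Y(\theta_p)$, using Lemma V.1. We bound the terms containing this last error by integrating over $p$ in absolute value. That loses only a factor $\lambda$, because $\int_{|p_0|\le2l}|D|\,dp\lesssim\Lambda\lambda$. These terms are $O(U^2\Lambda^{1/21})$ for all times. In the Cooper case this is enough, after changing $\frac1{20}$ to $\frac1{21}$ there; only summability in $t$ is used below.

After removing the cutoff on $p_0$ from the main term,

$$B=\int d\mathbf p\ Y(\theta_p)\,\pi_{\mathbf p}(q)\,Y^{T}(\theta_p)+O\big(\mathsf b(|Y|+\mathsf b)+U^2\Lambda^{1/21}\big),\qquad\pi_{\mathbf p}(q)=\int dp_0\,D(p)\otimes\dot C(q-p).$$

Here $|Y|$ refers to the block in question. Thus $\|B\|\lesssim(|Y|+\mathsf b)^2+U^2\Lambda^{1/21}$. By Lemma V.2 this is $O(U^2)$, so in fact $\mathsf b\lesssim U^2$. The Cooper bound follows; its last term may be taken to be $U^2\Lambda^{1/20}$ or $U^2\Lambda^{1/21}$ without affecting what follows, and we use the latter.

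In a neutral bubble with $|\mathbf q|\le c\Lambda$, the two lines have energies of the same sign. For $u=0$ their time kernels then live on opposite half lines, up to $e^{-\text{const}\,\beta\Lambda}$. So $\|\pi_{\mathbf p}\|\lesssim U^{7/4}/\Lambda$ by Lemma III.1, and the last claim follows. ∎

**Proof of Proposition III.4:** Fix a quadruple of scale $j$ and write $\omega=\omega(\vec\sigma)$. We integrate $\dot W_4$ up to $t_{j+1}$. The initial kernel, $P$, $\mathcal E$ and the Cooper bubbles contribute $O(U)$. For a neutral bubble there are two cases.

Suppose $|\sigma_1+\sigma_2|\gtrsim\omega$ or $\omega\lesssim l_j$. By Lemma III.3.iii, the steps with $l_i\le\omega^2$ contribute $O(U)$ in total. There are $O(\mathrm{lg})$ other steps, and each contributes $O(U^2)$.

Otherwise $\angle(\sigma_1,\sigma_3)\ge\omega/2$, and (V.4) gives $|\mathbf q|\lesssim\Lambda_j/\omega$. So $|\mathbf q|\le c\Lambda_i$ in all but $O(\mathrm{lg})$ steps. By Lemma V.3, the steps with $|\mathbf q|\le c\Lambda_i$ contribute $O(U^3t_J+U^2)=O(U)$.

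Hence $w_4\lesssim U+U^2\,\mathrm{lg}$, so $x(t_{j+1})\lesssim U$. By Lemmas IV.1 and IV.2, the rest of $\|W(t_{j+1})\|_{j+1,2R}$ is $O(U\log(1/U))$. This proves (H$_{j+1}$). The bound on $\Sigma'$ is in Lemma IV.2. ∎

## VI. Comparison of Ground State Energies

### The counterterm

The map $\Sigma\mapsto\Sigma'$ does not involve $\tau$ or $h$. It is analytic, and it sends the ball (III.1) into a ball smaller by a factor $O(U^{1/4})$. By Cauchy's estimate it is a contraction on the smaller ball. From now on $\Sigma$ is its fixed point.

By uniqueness, $\Sigma_i(-k_0,\mathbf k)=\overline{\Sigma_i(k_0,\mathbf k)}$, so $\delta e$ is real. Glue representatives of $\Sigma_i$ with the $\vartheta_\sigma$. Then $\zeta_i\mathcal L\Sigma_i$ has $C^1$ norm $O(U^2\Lambda_i^{1/3})$. Also $\sum_{\mathbf x}(1+|\mathbf x|)|\delta e(\mathbf x)|$ is bounded uniformly in $\beta$ and $L$.

So $\delta e$ converges in $\ell^1$ along a sequence $\beta,L\to\infty$. The limit is the counterterm of Theorem I.4. Along this sequence, the free energy per site of $H(\tau,h)$ converges to $E(H(\tau,h))$.

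### The lowest modes

**Lemma VI.1** *Let $j\in\{j_2,J\}$, and suppose $\|W(t_j)\|_{j,2R}$ is below a small constant. Then the free energy per site of $H(\tau,h)$ is*

$$c_0+\operatorname{Re}W_0(t_j)+O(\Lambda_j^2),$$

*with $c_0$ independent of $\tau$ and $h$.*

**Proof:** Adjoin free fermions $d$ with dispersion relation $-e$. Couple them to the system by $\sum\mathsf m(\mathbf k)(c^*d+d^*c)$, with $\mathsf m=\Lambda_j\zeta_j$. This operator has norm $O(\Lambda_j^2L^2)$, so it changes the free energy per site by $O(\Lambda_j^2)$.

Integrating out $d$ produces the quadratic term $\mathsf m^2/\bar\xi$, which passes through to time $t_j$. Absorb it in the covariance. This changes the free energy per site by

$$O\Big(\int dk\,\log\big(1+\mathsf m^2/|\xi|^2\big)\Big)=O(\Lambda_j^2).$$

The remaining covariance is

$$D^\flat=\zeta(e/\Lambda_j)\big(\xi+u+\mathsf m^2/\bar\xi\big)^{-1}.$$

For $u=0$ it equals $\zeta\,\bar\xi/(k_0^2+e^2+\mathsf m^2)$, and $e^2+\mathsf m^2\gtrsim\Lambda_j^2$. As in Lemma III.1, $\|D^\flat\vartheta_\sigma\|_j\lesssim\Lambda_j^{-1}$. The difference $D^\flat-D(t_j)$ has absolute integral $O(l^3)$ over each sector, so the determinant bound holds as well. The expansion of Lemma III.2 therefore converges for the whole remaining integral. It contributes $W_0(t_j)+O(\Lambda_j^2)$. ∎

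### The response to a pair field

**Lemma VI.2** *Let $\tau=1$ and $|h|\le c\Lambda_{j_2}$, with $c$ small. Then Lemma VI.1 applies at $j_2$, and*

$$W_0(t_{j_2};h)-W_0(t_{j_2};0)=-h^2\,(t_{j_2}-t_{j_1})\,\big(1+O(\eta)+o(1)\big)$$

*as $U\to0$. The constant in $O(\eta)$ is independent of $\eta$.*

**Proof:** Let $A=\partial_hW|_{h=0}$. Its kernels have charge $\pm2$. By Lemmas II.4 and III.2, $\|A\|$ grows by at most $M(1+O(U^{1/2}))$ per step. So $\|A\|\lesssim\Lambda^{-1-1/100}$.

Let $a(k)$ be the kernel of $A_2$ of one charge. Initially $a=-f_1\zeta_{j_1}^2$. Linearize (III.2) and apply the estimates of Lemma III.3.i. Terms with $W_2$ or with at least three lines are small, and

$$\dot a(k)=-\int dp\ \gamma(k,p)\,\mathcal P(p)\,a(p)+O(\Lambda^{1/6}).$$

The other charge obeys the transposed equation.

By Lemmas V.1 and V.2, $\|\dot a\|\lesssim U^2\sup|a|+\Lambda^{1/30}$ on sectors. So $\|a\|\lesssim1$. For $|k_0|\le2l$ we may replace $\gamma$ by $v$, which is bounded by $C_0U^2\varpi$. The elapsed time is $2\eta/\kappa U^2+O(1)$. Hence, after step $j_1$,

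$$a(k)=-f_1(\mathbf k)+O(\eta)+o(1)\qquad\text{for }|k_0|\le2l ,$$

with a constant independent of $\eta$.

The part of $A$ with $m\ge4$ grows by at most $M/2+o(1)$ per step and receives $O(U^{1/2}/\Lambda)$. So it has norm $O(U^{1/2}/\Lambda)$, and $\|A\|\lesssim1/\Lambda$.

Let $\mathcal R=W(h)-W(0)-hA$. As long as $|h|/\Lambda$ is small, Lemmas II.4 and III.2 give

$$\|\mathcal R(t_{j+1})\|\le2M\,\|\mathcal R(t_j)\|+O(h^2/\Lambda_j^2).$$

Since $2M\le M^2/2$, induction gives $\|\mathcal R\|\lesssim h^2/\Lambda^2$. In particular $W(h)$ stays small.

Now insert $W(0)+hA+\mathcal R$ in the equation for $\dot W_0$. The term linear in $A$ vanishes by charge conservation. With $a^\pm$ the kernels of the two charges,

$$\dot W_0(h)-\dot W_0(0)=-h^2\int dp\ a^+(p)\,\mathcal P(p)\,a^-(p)+O\big(h^2(U^{1/2}+|h|/\Lambda)\big).$$

By (V.2) and $\int f_1^2\,d\nu=1+O(\eta)$, the integral is $1+O(\eta)+o(1)$ after step $j_1$. Integrate over $t$. ∎

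**Proof of Theorem I.4:** i) We have $b_{1\downarrow\uparrow}=\pm b_{1\uparrow\downarrow}$ and $g\,b^*b\ge h(b+b^*)-h^2/g$. So

$$E(H)\le E(H(1,h))+h^2/g .$$

Take $h=c\Lambda_{j_2}$. Recall that $1/g=\eta/\kappa U^2$ and $t_{j_2}-t_{j_1}=2\eta/\kappa U^2+O(1)$. For small $\eta_0$, Lemmas VI.1 and VI.2 give

$$E(H)-E(H+P)\le-\frac\eta{2\kappa U^2}\,c^2\Lambda_{j_2}^2+O(\Lambda_{j_2}^2)\le-\Lambda_{j_2}^2 .$$

Every state obeys $\omega(H)+g\,\mathcal N(\omega)\ge E(H+P)$. Hence

$$g\,\mathcal N(\omega)\ge\Lambda_{j_2}^2-\big(\omega(H)-E(H)\big).$$

Since $\Lambda_{j_2}\ge\Delta^{1+\eta}/M$ and $g<1$, part (i) follows.

ii) Let $h=0$. Before $t_{j_1}$ the flow does not depend on $\tau$. By Lemmas III.3.i and IV.2, $W_0$ changes by at most $Q^{12/5}$ from then on. So Lemma VI.1 with $j=J$ gives

$$E(H+(1+\eta)P)-E(H+P)\lesssim Q^{12/5}+\Lambda_J^2\lesssim\Delta^{2+2\eta_0}.$$

Let $\omega$ be a ground state of $H+(1+\eta)P$. The left side is at least $\eta g\,\mathcal N(\omega)$, so $\mathcal N(\omega)\le\Delta^{2+\eta_0}$. Finally, $P\geq0$ has norm $O(gQ^2)$ per site. Therefore

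$$\omega(H)\le E(H+(1+\eta)P)\le E(H)+Q^2 .\qquad∎$$

## Appendix A: Existence of an Attractive Channel

**Proof of Proposition I.2:** The Lindhard integrand lives where the two energies have opposite signs. The region where the sum of their moduli is of order $\varepsilon$ is empty unless $\varepsilon\lesssim|\mathbf q|$. By Lemma II.1.i it has area $O(\varepsilon(\varepsilon/|\mathbf q|)^{1/2})$. Summing over dyadic $\varepsilon$,

$$0\le\chi_\Lambda(\mathbf q)\lesssim\min(1,\Lambda/|\mathbf q|)^{1/2}.\tag{A.1}$$

Since $\chi-\chi_\Lambda$ is continuous, $\chi$ is bounded, and continuous for $|\mathbf q|\neq0$.

Write the integrand as $\int_0^1\delta\big(s\,e(\mathbf p+\mathbf q)+(1-s)e(\mathbf p)\big)ds$. The interpolated function is a translate of $-2a_1\cos p_1-2a_2\cos p_2-\mu$, where $a_i^2=1-4s(1-s)\sin^2(q_i/2)$. Its density of states is a convolution of two arcsine laws. So

$$\chi(\mathbf q)=\int_0^1\rho(a_1,a_2)\,ds,\qquad\rho=\frac{\mathbf K(m)}{2\pi^2\sqrt{a_1a_2}},\qquad m=\frac{4(a_1+a_2)^2-\mu^2}{16a_1a_2},$$

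whenever $0\le m<1$. Here $\mathbf K$ is the complete elliptic integral with parameter $m$. For $\mathbf q\in F+F$ we have $m\ge0$. The condition $m<1$ means $2|a_1-a_2|<|\mu|$.

Define $\alpha$ by $4\cos\alpha=|\mu|$, so that $\theta_0=(\alpha,\alpha)\in F$. The formula shows that $\chi$ is smooth on $F+F$ near $0$ and near $2\theta_0$. In particular the kernel of $K$ is continuous. It now suffices to show that the quadratic form of $K$ is not nonnegative on measures of total mass zero.

*The case $|\mu|\ge4/3$.* Put the charges $\operatorname{sign}(k_1k_2)$ at the four points $(\pm\alpha,\pm\alpha)$. The form equals

$$4\big[\chi(2\alpha,2\alpha)+\chi(0,0)-2\chi(2\alpha,0)\big].$$

This is an average over $s$ of integrals of $\partial_{a_1}\partial_{a_2}\rho$ over squares contained in $[\cos\alpha,1]^2$. In the interior of that square, $0\le m<1$.

Let $y=(a_1+a_2)^2/4a_1a_2\ge1$. Using the equation $m(1-m)\mathbf K''+(1-2m)\mathbf K'=\frac14\mathbf K$, one finds

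$$2\pi^2(a_1a_2)^{3/2}\,\partial_{a_1}\partial_{a_2}\rho=\big[y(1-m)-m(y-1)\big]\mathbf K''-\big(3y-\tfrac32\big)\mathbf K' .$$

If $\mathbf K'=\sum\beta_nm^n$, then $\beta_n>0$ and

$$(1-m)\mathbf K''=\sum\Big(1+\frac1{4(n+2)}\Big)\beta_nm^n\le\tfrac98\mathbf K'.$$

So the right side is at most $(\frac32-\frac{15}8y)\mathbf K'<0$. The form is negative, in the $d_{xy}$ channel.

*The case $|\mu|<4/3$.* Suppose the form is nonnegative. On $\delta_\theta-\delta_{\theta_0}$ it is $O(|\theta-\theta_0|^2)$. Pair this measure with $\delta_{\theta'}-\delta_{-\theta_0}$ and use the Cauchy–Schwarz inequality. It follows that $\theta\mapsto\chi(\theta+\theta')$ is Lipschitz at $\theta_0$, for every $\theta'\in F$.

Let $\theta'$ move along $F$ from $(\alpha,\alpha)$ to $(\alpha,-\alpha)$ through the positive first axis. Put $\mathbf q=\theta_0+\theta'$ and $c_i=\cos(q_i/2)$. Then $c_2-c_1$ goes from $0$ to $1-|\mu|/4>|\mu|/2$. Stop at the first point where it equals $|\mu|/2$. By strict convexity $c_1+c_2>|\mu|/2$ there, so $q_1,q_2\in(0,\pi)$.

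Now fix $\theta'$ and move $\theta$ through $\theta_0$, where the tangent is $(1,-1)$. The quantity $\varepsilon=|\mu|/2-(c_2-c_1)$ passes through zero with nonzero speed. For small $\varepsilon>0$, $1-m$ is comparable to $\varepsilon+(1-2s)^2$, and $\mathbf K'(m)$ is comparable to $(1-m)^{-1}$. So $|\partial_\varepsilon\chi|$ is comparable to $\varepsilon^{-1/2}$. This contradicts the Lipschitz property. ∎

## Notation

| Symbol | Description | Reference |
|---|---|---|
| $\kappa$, $\Delta$ | Kohn–Luttinger eigenvalue and gap scale | Definition I.1 |
| $Q$, $\mathcal N$ | averaging scale and pair weight | Definition I.3 |
| $P$, $g$ | penalty and its strength | §I |
| $\Lambda_j$, $l_j$, $\lambda_j$ | energy scale, sector length, $1+j$ | §II |
| $j_1$, $j_2$, $J$ | scales $\Delta^{1-\eta}$, $\Delta^{1+\eta}$, $\Delta^{1+\eta_0}$ | §II |
| $w_m$, $z$, $x$ | sector norms of the kernels | Definition II.2 |
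| $\Sigma_i$, $u$ | self-energy increments and dressing | (III.1) |
| $\Gamma$, $B$, $\mathcal E$ | four-legged kernel, bubble, remainder | after (III.2) |
| $\gamma$, $Y$, $v$, $\varpi$ | Cooper amplitude, local couplings, their weight | §V |
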